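# Anisotropic Forms and Hypothesis K

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $F(\mathbf x)=m$, where $F$ is an integral form in any number of variables with no non-trivial zero modulo some prime. From Vojta's height inequality we deduce that it has $O(B^\epsilon)$ solutions of size at most $B$, uniformly in $m$ and in the coefficients of $F$. It follows that Hypothesis K of Hardy and Littlewood holds for $k$-th powers whenever $k+1$ is prime. In particular, $m$ is a sum of four fourth powers in $O(m^\epsilon)$ ways.

## Introduction

Let $F\in\mathbb Z[X_1,\dots,X_n]$ be a form of degree $d\ge n$ and let $m$ be a positive integer. Our subject is the number of integer solutions of
$$F(\mathbf x)=m.\tag{1}$$
If $n=2$, $d\ge3$ and $F$ is irreducible, this is a Thue equation. Bombieri and Schmidt [4] showed that it has $O(d^{1+\omega(m)})$ primitive solutions, where $\omega(m)$ counts the primes dividing $m$, and Stewart [24] replaced $m$ here by a suitable divisor. Thunder [25] obtained estimates of this kind from lattices. When $m$ is prime to the discriminant, the primitive solutions lie in $\prod_{p\mid m}c_F(p)$ sublattices of index $m$, where $c_F(p)$ is the number of linear factors of $F$ over $\mathbb Q_p$.

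These estimates show that a Thue equation has $O(m^\epsilon)$ solutions. Their proofs begin by factoring $F$ into linear forms, and when $n\ge 3$ there is usually no such factorization. The classical test case is the number $r_k(m)$ of solutions of
$$x_1^k+\cdots+x_k^k=m$$
in non-negative integers. In their work on Waring's problem, Hardy and Littlewood [12] proposed the following in 1925.

**Hypothesis K (Hardy and Littlewood).** *For every $\epsilon>0$ we have $r_k(m)=O(m^\epsilon)$.*

This is true for $k=2$. Mahler [20] disproved it for $k=3$ by means of the identity
$$(9U^4)^3+(3U-9U^4)^3+(1-9U^3)^3=1.\tag{2}$$
Erdős [7] showed that, for every $k\ge 3$, $r_k(m)$ exceeds $\exp(c_k\log m/\log\log m)$ infinitely often. He expected the hypothesis to fail for all $k\ge4$ as well (see [3]). To our knowledge it has not been decided for any such $k$.

We will prove Hypothesis K for $k=4,6,10,12,16,18,\dots$, that is, whenever $k+1$ is prime. This will be a special case of a bound that extends the $m^\epsilon$ estimate for Thue equations to any number of variables. Our Diophantine input is the following case of Vojta's Main Conjecture [27]. Here $h$ denotes a logarithmic Weil height, and $N_D$ is the sum over the finite places of the local heights attached to $D$.

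**Vojta's Inequality.** *Let $X$ be a smooth projective variety over $\mathbb Q$, let $D$ be a reduced divisor with simple normal crossings, let $A$ be an ample divisor and let $\epsilon>0$. Then*
$$h_{K_X+D}(P)\le N_D(P)+\epsilon h_A(P)+O(1)$$
*for all $P\in X(\mathbb Q)$ outside a proper Zariski closed subset.*

A stronger statement is Theorem A of the recent preprint [22], and we take the inequality from there without reproving it. Theorems 3 and 4 and the Corollary below depend on it. Theorems 1 and 2 do not.

Two definitions are needed for our results. All fields have characteristic zero and all varieties are geometrically integral. A *rationally connected variety* is understood to be smooth, projective and rationally connected over an algebraic closure. It may be a single point.

We call a form $F$ over a field $L$ *strongly anisotropic over $L$* if no rationally connected variety over $L$ admits an $L$-morphism to the projective hypersurface $F=0$. For a binary form this just says that there is no linear factor over $L$. The form $X_1^2+X_2^2+X_3^2$ is not strongly anisotropic over $\mathbb Q$, since a conic is rationally connected. The property can often be verified at a single prime.

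**Theorem 1.** *A form $F\in\mathbb Z[X_1,\dots,X_n]$ of degree $d$ is strongly anisotropic over $\mathbb Q$ in each of the following cases.*

*(a) For some prime $p$, the form $F$ has no non-trivial zero in $\mathbb F_p^n$.*

*(b) The degree $d$ is a power of a prime $\ell$, we have $F=\sum a_iX_i^d$ with all $a_i\neq0$, and for some prime $p\ne\ell$ the numbers $\operatorname{ord}_p(a_i)$ are distinct modulo $d$.*

For a binary form and a prime not dividing its discriminant, (a) is the condition $c_F(p)=0$. Every irreducible binary form of degree at least 2 has such a prime. Whenever $n\le d$, a positive proportion of all forms satisfy (a): it suffices that $F$ be congruent modulo $p$ to the norm of $\mathbb F_{p^d}$ restricted to an $n$-dimensional subspace.

Next let $Y\subseteq\mathbb A^n$ be a closed subvariety of positive dimension, with closure $\overline Y\subseteq\mathbb P^n$. A *model* of $Y$ is a pair $(X,D)$ in which $X$ is a smooth projective variety with a birational morphism to $\overline Y$, and $D$ is the reduced inverse image of the hyperplane at infinity. We require $D$ to have simple normal crossings.

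We call $Y$ *exceptional* if $K_X+D$ is not pseudo-effective. This does not depend on the model (Lemma 1) and is unaffected by extending the ground field. The curve given by (2) is exceptional, and so is a sphere of dimension at least 2.

**Theorem 2.** *Let $f\in L[X_1,\dots,X_n]$ be a non-constant polynomial whose leading form is strongly anisotropic over $L$. Then the hypersurface $f=0$ contains no exceptional variety $Y$ over $L$ in which $Y(L)$ is Zariski dense.*

Our main result is the following. We write $\|\cdot\|$ for the maximum norm.

**Theorem 3.** *For all $n,d\ge1$ and $\epsilon>0$ there is a constant $C=C(n,d,\epsilon)$ with the following property. Let $f\in\mathbb Z[X_1,\dots,X_n]$ have degree $d$, and suppose that its leading form is strongly anisotropic over $\mathbb Q$. Then for all $B\ge1$,*
$$\#\{\mathbf x\in\mathbb Z^n: f(\mathbf x)=0,\ \|\mathbf x\|\le B\}\le CB^\epsilon .$$

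**Corollary.** *Hypothesis K holds whenever $k+1$ is prime. More generally, let $p$ be a prime, let $p-1$ divide $k$, and let $n\le p-1$. Then every positive integer $m$ has $O_{k,\epsilon}(m^\epsilon)$ representations as a sum of $n$ non-negative $k$-th powers.*

*Proof.* Modulo $p$, the sum $x_1^k+\cdots+x_n^k$ counts the $x_i$ that are not divisible by $p$. Since $n<p$, it vanishes only when $p$ divides every $x_i$. By Theorem 1(a) we may apply Theorem 3 to $f=X_1^k+\cdots+X_n^k-m$ with $B=m^{1/k}$. ∎

For comparison, fixing two variables and using the divisor bound gives only $r_4(m)=O(m^{1/2+\epsilon})$. Erdős's lower bound shows that $m^\epsilon$ in the Corollary cannot be replaced by a power of $\log m$. Theorem 1(b) gives the analogue of Hypothesis K for forms such as $X_1^5+2X_2^5+4X_3^5+8X_4^5+16X_5^5$. We do not decide Hypothesis K itself when $k\ge5$ and $k+1$ is composite, and our proof gives no value for $C$.

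For cubes the method shows that identities like (2) are the only obstacle. Call a solution of (1) *$C$-parametric* if it equals $\mathbf p(u)$, where $u\in\mathbb Q$ and $\mathbf p\in\mathbb Q[U]^n$ is non-constant, has degree at most $C$, and satisfies $F(\mathbf p(U))=m$.

**Theorem 4.** *For all $d\ge3$ and $\epsilon>0$ there is a constant $C=C(d,\epsilon)$ with the following property. If $F$ is a non-singular integral ternary form of degree $d$, $m\neq0$ and $B\ge1$, then all but at most $CB^\epsilon$ solutions of (1) with $\|\mathbf x\|\le B$ are $C$-parametric.*

The proof of Theorem 3 has two halves. Vojta's inequality shows that any set of $B^\epsilon$ integer points must accumulate on an exceptional variety. This alone is not enough. The level sets of $X_1^k+\cdots+X_k^k$ do contain exceptional varieties over $\mathbb C$, and we cannot list them. Definiteness does not exclude them over $\mathbb Q$ either, as the identity
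$$\sum_{1\le i<j\le4}\big((x_i+x_j)^4+(x_i-x_j)^4\big)=6(x_1^2+x_2^2+x_3^2+x_4^2)^2$$
shows. The second half therefore looks at infinity. An exceptional variety with dense rational points has a rationally connected variety mapping to its boundary, and this forces a zero of $F$ modulo every prime.

Several of the ideas come from earlier work.

- McKinnon [21] counted rational points by applying Vojta's conjecture to blow-ups. Blow-ups along a diagonal are used for counting in [29].
- Obtaining uniformity from fibre powers is due to Caporaso, Harris and Mazur [6].
- Radomskii [23] recently applied [22] to many points at once in order to bound the lattice points on short arcs of circles.
- Sorting points into residue classes and descending to subvarieties follows Heath-Brown [13].
- Our use of log canonical centres is modelled on the work of Kollár [16] and of Hogadi and Xu [14] on a conjecture of Ax.

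## Obstructions at a Single Prime

In this section we prove Theorem 1 from two known results.

The first is due to Esnault [8]. Let $Z$ be a smooth projective variety over $\mathbb Q_p$ whose geometric étale cohomology is supported in codimension at least 1 in every positive degree. Then every flat projective model of $Z$ over $\mathbb Z_p$, regular or not, has a point over $\mathbb F_p$. Rationally connected varieties satisfy the hypothesis, by the decomposition of the diagonal [2].

The second is due to Esnault, Levine and Wittenberg [9]. Let $Z$ be a smooth projective variety over the maximal unramified extension $\mathbb Q_p^{\rm ur}$. Its *index* is the greatest common divisor of the degrees of its closed points. Then the part of the index prime to $p$ divides $\chi(Z,\mathcal O_Z)$.

*Proof of Theorem 1.* Suppose that $Z\subseteq\mathbb P^N$ is a rationally connected variety over $\mathbb Q$ with a morphism to the hypersurface $F=0$ in $\mathbb P^{n-1}$.

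In case (a), extend scalars to $\mathbb Q_p$ and let $\mathcal Z$ be the closure of the graph of this morphism in $\mathbb P^N\times\mathbb P^{n-1}$ over $\mathbb Z_p$. Then $\mathcal Z$ is a flat projective model of $Z$, and $F$ vanishes on it. By Esnault's theorem $\mathcal Z$ has a point over $\mathbb F_p$. The second projection of this point is a non-trivial zero of $F$ modulo $p$, contrary to hypothesis.

In case (b) we use $\chi(Z,\mathcal O_Z)=1$. The index of $Z$ over $\mathbb Q_p^{\rm ur}$ is thus a power of $p$. Hence $F$ has a non-trivial zero $\mathbf x$ in an extension of $\mathbb Q_p^{\rm ur}$ whose degree $e$ is prime to $\ell$. Let $v$ be the valuation of this extension with value group $\mathbb Z$. For $x_i\ne0$ we have
$$v(a_ix_i^d)\equiv e\operatorname{ord}_p(a_i)\pmod d .$$
Since $e$ is prime to $d$, the non-zero terms of $F(\mathbf x)$ have distinct valuations. Their sum cannot vanish, and we again have a contradiction. ∎

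## Proof of Theorem 2

We use the terminology of [18] for singularities of pairs, abbreviating log canonical, divisorially log terminal and Kawamata log terminal to lc, dlt and klt. An lc centre is always a proper subvariety.

**Lemma 1.** *Let $\sigma:X'\to X$ be a birational morphism of smooth projective varieties. Let $D$ be a reduced divisor on $X$ and $D'$ its reduced inverse image, both with simple normal crossings. Then*
$$K_{X'}+D'=\sigma^*(K_X+D)+R,$$
*where $R$ is effective and is contracted by $\sigma$. In particular, $K_X+D$ is pseudo-effective if and only if $K_{X'}+D'$ is.*

*Proof.* A form of top degree with logarithmic poles along $D$ pulls back to one with logarithmic poles along $D'$. Hence $R$ is effective. It vanishes where $\sigma$ is an isomorphism. The last assertion follows on applying $\sigma^*$ and $\sigma_*$. ∎

Any two models of $Y$ are dominated by a third, so the notion of an exceptional variety is well defined. The next lemma records what we need from the minimal model program.

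**Lemma 2.** *Let $X$ be a smooth projective variety over $L$ and $D$ a reduced divisor with simple normal crossings. Suppose that $K_X+D$ is not pseudo-effective. Then there are normal projective varieties $X'$ and $S$, a birational map $\psi:X\dashrightarrow X'$ and a morphism $g:X'\to S$, all defined over $L$, such that the following hold with $D'=\psi_*D$.*

*(i) The pair $(X',D')$ is dlt.*

*(ii) The map $\psi^{-1}$ is an open immersion on an open set $V\subseteq X'$ that meets every prime divisor of $X'$ and every lc centre of $(X',D')$.*

*(iii) We have $\dim S<\dim X'$ and $g_*\mathcal O_{X'}=\mathcal O_S$, and $-(K_{X'}+D')$ is $g$-ample.*

*Proof.* Choose an ample $\mathbb Q$-divisor $A$ so small that $K_X+D+A$ is not pseudo-effective. Choose $\Delta\sim_{\mathbb Q}D+A$ with $(X,\Delta)$ klt. The $(K_X+\Delta)$-minimal model program with scaling of a large multiple of $A$ ends with a Mori fibre space $g:X'\to S$. This is [1, Corollary 1.3.3]; see [19] for fields that are not algebraically closed.

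At each step the chosen extremal ray is negative for $K+D+A$ and trivial for $K+D+(1+\lambda)A$ with some $\lambda>0$, where we keep the same letters for the transformed divisors. The ray is therefore positive for $A$ and negative for $K+D$. So every step is also a step of a $(K_X+D)$-minimal model program. This gives (iii), and it gives (i) by [18, Corollary 3.44].

No step extracts a divisor. By [18, Lemma 3.38], discrepancies never decrease in a step, and they increase strictly for divisors whose centre lies in the locus that is modified. A divisor of discrepancy $-1$ for $(X',D')$ thus has discrepancy $-1$ at every stage. Every step is therefore an isomorphism at the generic point of its centre. This gives (ii). ∎

**Lemma 3.** *Let $G$ be a normal projective variety over $L$ and $\Delta\ne0$ a reduced divisor. Suppose that $(G,\Delta)$ is dlt and $-(K_G+\Delta)$ is ample. Then over $\overline L$ the pair has exactly one minimal lc centre $Z$. This centre is defined over $L$, and its desingularizations are rationally connected.*

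*Proof.* We work over $\overline L$. The components of $\Delta$ are lc centres, so minimal ones exist.

Let $W$ be any non-empty union of lc centres, with its reduced structure. The vanishing theorem of Ambro and Fujino [10, Theorem 11.1] says that $H^1(G,\mathcal I_W\otimes\mathcal O_G(M))=0$ for every Cartier divisor $M$ such that $M-(K_G+\Delta)$ is ample. Taking $M=0$, we find that $H^0(G,\mathcal O_G)\to H^0(W,\mathcal O_W)$ is onto. Hence $W$ is connected, and any two lc centres meet.

The intersection of two lc centres is a union of lc centres [10, Theorem 9.1]. It follows that there is only one minimal centre $Z$. Being unique, it is stable under $\operatorname{Gal}(\overline L/L)$, and so it is defined over $L$.

By adjunction for dlt pairs [17, Theorems 4.16 and 4.19], $Z$ is normal and
$$(K_G+\Delta)|_Z\sim_{\mathbb Q}K_Z+\Delta_Z$$
for an effective $\mathbb Q$-divisor $\Delta_Z$. The pair $(Z,\Delta_Z)$ is klt because $Z$ is minimal, and $-(K_Z+\Delta_Z)$ is ample. By Zhang's theorem [28], the desingularizations of a projective variety carrying such a pair are rationally connected. ∎

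*Proof of Theorem 2.* Let $F$ be the leading form of $f$. Suppose that $Y$ is an exceptional variety in $f=0$ and that $Y(L)$ is dense. Choose a model $(X,D)$ over $L$, with morphism $\phi:X\to\overline Y$. The homogenization of $f$ vanishes on $\overline Y$. Therefore $\phi(D)$ lies in the hypersurface $F=0$ of the hyperplane at infinity.

Apply Lemma 2, and identify $V$ with an open subset of $X$. There is a dense open set $S_0\subseteq S$ over which every fibre $G$ of $g$ has the following properties, where $\Delta=D'|_G$.

1. The fibre $G$ is a normal variety of positive dimension, $\Delta$ is reduced, $(G,\Delta)$ is dlt, and $-(K_G+\Delta)$ is ample.
2. The set $G\setminus V$ has codimension at least 2 in $G$ and contains no lc centre of $(G,\Delta)$.
3. The map $\phi$ is not constant on $G\cap V$.

Property 1 follows from generic smoothness, applied to the strata of a log resolution. The same argument shows that the lc centres of a general fibre are the components of its intersections with those lc centres of $(X',D')$ that dominate $S$. Property 2 then follows from Lemma 2(ii) by counting dimensions. Property 3 holds because $\phi$ is birational.

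Since $Y(L)$ is dense in $Y$, the set $S(L)$ is dense in $S$. We may thus take $G$ to be the fibre over a point of $S_0(L)$. Then $(G,\Delta)$ is defined over $L$.

We claim that $\Delta\neq0$. Otherwise $\phi$ maps $G\cap V$ into $\mathbb A^n$. By normality and property 2, its coordinates extend to regular functions on the projective variety $G$. They are then constant, which contradicts property 3.

Now let $Z\subseteq\Delta$ be the centre given by Lemma 3. It meets $V$, and $Z\cap V\subseteq D$. Hence $\phi$ defines a rational map over $L$ from $Z$ to the hypersurface $F=0$. A desingularization of the graph of this map is a rationally connected variety over $L$ with a morphism to $F=0$. This contradicts the hypothesis on $F$. ∎

## Proof of Theorems 3 and 4

We first need a known consequence of weak positivity, and we include the deduction. It is this lemma that makes our estimates uniform in the coefficients.

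**Lemma 4.** *Let $\pi:X\to T$ be a surjective morphism of smooth projective varieties over $\mathbb Q$ with geometrically integral generic fibre. Let $D$ be a reduced divisor on $X$ with simple normal crossings. If $K_X+D$ is pseudo-effective on the generic fibre, then $K_X+D-\pi^*K_T$ is pseudo-effective.*

*Proof.* We may work over $\mathbb C$ and assume $\dim T>0$. Take a smooth very ample divisor $A$ such that $D+A$ is reduced and has simple normal crossings. Put $\Delta=D+\eta A$, where $0<\eta<1$ is rational.

By [26, Lemma 7.3] there are birational morphisms $\sigma:X'\to X$ and $\tau:T'\to T$ from smooth projective varieties, and a morphism $\pi':X'\to T'$ with $\tau\pi'=\pi\sigma$, with the following property: $\sigma$ contracts every divisor whose image in $T'$ has codimension at least 2. Let $\Delta'$ be the strict transform of $\Delta$ plus the reduced exceptional divisor of $\sigma$. After blowing up $X'$ further, we may assume that $\Delta'$ has simple normal crossing support.

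We have $K_{X'}+\Delta'\ge\sigma^*(K_X+\Delta)$, so this divisor is big on the generic fibre. For sufficiently divisible $l$, the sheaf
$$\pi'_*\mathcal O_{X'}\big(l(K_{X'}+\Delta'-\pi'^*K_{T'})\big)$$
is therefore non-zero. It is weakly positive by [5, Theorem 4.13] or [11, Theorem 1.1].

Fix an ample divisor $M$ on $T'$. By weak positivity, for every $a\ge1$ there is a $b\ge1$ such that
$$abl(K_{X'}+\Delta'-\pi'^*K_{T'})+b\,\pi'^*M$$
has a non-zero section over the complement of a subset of codimension at least 2 in $T'$. The divisors lying over that subset are contracted by $\sigma$. Pushing forward and using $K_{T'}\ge\tau^*K_T$, we find that
$$K_X+D+\eta A-\pi^*K_T+\frac1{al}\,\sigma_*\pi'^*M$$
is $\mathbb Q$-linearly equivalent to an effective divisor. Let $a\to\infty$ and then $\eta\to0$. ∎

We will argue by contradiction, and it is convenient to treat a sequence of counterexamples as one object. Fix a non-principal ultrafilter on $\mathbb N$, and let ${}^*\mathbb Z\subset{}^*\mathbb Q\subset{}^*\mathbb R$ be the corresponding ultrapowers. An *internal* set is an ultraproduct of sets. Cardinalities, heights and the inequalities between them carry over termwise. We will use countable saturation: if every finite subfamily of a countable family of internal sets has a common point, then so does the whole family.

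Fix $B\in{}^*\mathbb R$ larger than every real number, and put $H=\log B$. We write $a=O(H)$ if $|a|\le cH$ for some real $c$. We write $a=o(H)$ if this holds for every real $c>0$. The elements of ${}^*\mathbb Q$ of height $O(H)$ form a subfield $\mathbb Q_H$.

For a non-empty internal set $\mathcal S\subseteq\{\mathbf x\in{}^*\mathbb Z^n:\|\mathbf x\|\le B\}$, let $\delta(\mathcal S)$ be the real number infinitely close to $(\log\#\mathcal S)/H$. Put $\delta(\emptyset)=0$. The value of $\delta$ on a finite union is the largest of its values on the parts.

**Proposition.** *If $\delta(\mathcal S)>0$, then there is an exceptional variety $Y\subseteq\mathbb A^n$ over ${}^*\mathbb Q$ in which $\mathcal S\cap Y$ is Zariski dense.*

The proof needs three more lemmas. Let $X$ be a projective variety over $\mathbb Q$. A point of $X({}^*\mathbb Q)$ is *generic* if it lies in no proper closed subset defined over $\mathbb Q$. If $P\in X(\mathbb Q_H)$, then $h_M(P)=O(H)$ for every Cartier divisor $M$.

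**Lemma 5.** *Let $X$ be a smooth projective variety over $\mathbb Q$ and let $P\in X(\mathbb Q_H)$ be generic.*

*(i) If $M$ is pseudo-effective, then $h_M(P)\ge o(H)$.*

*(ii) If $D$ is reduced with simple normal crossings, then $h_{K_X+D}(P)\le N_D(P)+o(H)$.*

*Proof.* Let $A$ be ample and let $\epsilon>0$ be rational. A multiple of $M+\epsilon A$ is linearly equivalent to an effective divisor over $\mathbb Q$, and this divisor does not contain $P$. Hence $h_M(P)\ge-\epsilon h_A(P)-O(1)$. Likewise $P$ avoids the closed set excluded in Vojta's inequality. Since $h_A(P)=O(H)$ and $\epsilon$ is arbitrary, both assertions follow. ∎

**Lemma 6.** *If $\delta(\mathcal S)>0$, then there is a closed subvariety $Y\subseteq\mathbb A^n$ over ${}^*\mathbb Q$, of positive dimension, with the following properties.*

*(i) We have $\delta(\mathcal S\cap Y)>0$, and $\delta(\mathcal S\cap Y')=0$ for every proper closed subset $Y'$ of $Y$.*

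*(ii) The variety $Y$ is defined over a finitely generated subfield $L$ of $\mathbb Q_H$.*

*Proof.* Among the closed subsets of $\mathbb A^n$ over ${}^*\mathbb Q$ with $\delta(\mathcal S\cap Y)>0$, choose a minimal one. It is irreducible, and it is the Zariski closure of the infinite set $\mathcal S\cap Y$. It therefore has positive dimension. Since its rational points are dense, it is geometrically integral.

The points of $\mathcal S\cap Y$ have coordinates in $\mathbb Q_H$. So the polynomials of bounded degree vanishing on $Y$ are cut out by linear equations over $\mathbb Q_H$. The ideal of $Y$ thus has finitely many generators with coefficients in $\mathbb Q_H$, which gives (ii). ∎

Fix such $Y$ and $L$, and write $Y_L$ for the variety over $L$. Since $\mathbb Q$ is algebraically closed in ${}^*\mathbb Q$, the field $L$ is the function field of a smooth projective variety $T$ over $\mathbb Q$, possibly a point. The inclusion $L\subset\mathbb Q_H$ gives a generic point $t\in T(\mathbb Q_H)$. We fix a real number $c_0$ with
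$$h_{K_T}(t)\ge-c_0H.\tag{3}$$

Choose a finitely generated subring $R$ of $L$ such that $\operatorname{Spec}(R\otimes\mathbb Q)$ is a dense open subset of $T$. Choose $w\in R[X_1,\dots,X_n]$ that vanishes on the singular locus of $Y_L$ but not on all of $Y_L$. Let $R'$ be the subring of $L(Y_L)$ generated by $R$, the coordinate functions and $1/w$. After inverting one more element of $R$, we may assume that
$$\mathcal U=\operatorname{Spec}R'\longrightarrow\operatorname{Spec}R$$
is smooth.

Each $\mathbf x\in\mathcal S\cap Y$ with $w(\mathbf x)\ne0$ gives an evaluation homomorphism $R'\to{}^*\mathbb Q$ extending the inclusion of $R$. For a prime $q$ of ${}^*\mathbb Z$, we call $\mathbf x$ *$q$-integral* if all values of this homomorphism have denominator prime to $q$. It suffices to check this on $1/w$ and on generators of $R$, so the condition is internal. Two $q$-integral points that are congruent modulo $q$ have the same reduction in $\mathcal U$.

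**Lemma 7.** *There are a real number $\eta>0$, a prime $q\ge B^\eta$ of ${}^*\mathbb Z$, and points $\mathbf x_1,\mathbf x_2,\ldots$ of $\mathcal S\cap Y$ with the following properties.*

*(i) The points are $q$-integral and are congruent to one another modulo $q$.*

*(ii) No proper closed subset of $Y$ defined over $L(\mathbf x_1,\dots,\mathbf x_{a-1})$ contains $\mathbf x_a$.*

*Proof.* Let $\mathcal S_1$ be the set of points of $\mathcal S\cap Y$ with $w\neq0$. Then $\delta(\mathcal S_1)>0$ by Lemma 6(i). Put $\eta=\delta(\mathcal S_1)/(2n)$.

For $\mathbf x\in\mathcal S_1$, form the product of the denominators of $1/w(\mathbf x)$ and of a fixed finite set of generators of $R$. This product is at most $B^{c_1}$, for a real $c_1$ independent of $\mathbf x$. So $\mathbf x$ fails to be $q$-integral for at most $c_1/\eta$ primes $q\ge B^\eta$.

Take an integer $c_2>c_1/\eta$. By Bertrand's postulate we may choose $c_2$ distinct primes between $B^\eta$ and $2^{c_2+1}B^\eta$. Every point of $\mathcal S_1$ is integral for at least one of them. Hence, for one of these primes $q$ and one residue class modulo $q$, the set $\mathcal S_2$ of $q$-integral points of $\mathcal S_1$ in that class satisfies $\#\mathcal S_2\ge\#\mathcal S_1/(c_2q^n)$. Thus
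$$\delta(\mathcal S_2)\ge\delta(\mathcal S_1)-n\eta>0 .$$

We choose the $\mathbf x_a\in\mathcal S_2$ in turn. There are only countably many proper closed subsets of $Y$ defined over $L(\mathbf x_1,\dots,\mathbf x_{a-1})$. By Lemma 6(i), no finite number of them cover $\mathcal S_2$. By saturation, some point of $\mathcal S_2$ avoids them all. ∎

*Proof of the Proposition.* By Lemma 6(i), $\mathcal S\cap Y$ is dense in $Y$. Suppose that $Y$ is not exceptional. Put $j=\dim Y$. The numbers $c_0$ and $\eta$ have already been fixed, so we may choose an integer $s\ge3$ with
$$\big((s-1)j-1\big)\eta>c_0.\tag{4}$$

Let $\mathcal U^s$ be the $s$-fold fibre power of $\mathcal U$ over $R$, and put $U=\mathcal U^s\otimes\mathbb Q$. Then $U$ is smooth over an open subset of $T$, and its generic fibre is a dense open subset of $Y_L^s$. So $U$ is a smooth variety over $\mathbb Q$. By Lemma 7(ii), the point
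$$P=(t,\mathbf x_1,\dots,\mathbf x_s)\in U(\mathbb Q_H)$$
generates a field of transcendence degree $\dim T+sj$. It is therefore generic.

By resolution of singularities, $U$ is an open subset of a smooth projective variety $X$ to which the projections extend as morphisms
$$\pi:X\to T,\qquad \phi_1,\dots,\phi_s:X\to\mathbb P^n .$$
Let $\Pi$ be the hyperplane at infinity, and let $D$ be the reduced divisor underlying $\sum_a\phi_a^*\Pi$. We may choose $X$ so that $D$ has simple normal crossings.

Let $(X_1,D_1)$ be a model of $Y_L$. By assumption $K_{X_1}+D_1$ is pseudo-effective. The same is then true of the log canonical divisor of the $s$-fold product of $(X_1,D_1)$. This product and the generic fibre of $(X,D)$ both map birationally to $\overline Y_L^{\,s}$, and in both cases the divisor is the reduced inverse image of $\overline Y_L^{\,s}\setminus Y_L^s$. Applying Lemma 1 to a common resolution, we see that $K_X+D$ is pseudo-effective on the generic fibre of $\pi$. Lemma 4, Lemma 5(i) and (3) now give
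$$h_{K_X+D}(P)\ge h_{K_T}(t)+o(H)\ge-c_0H+o(H).\tag{5}$$

Next we use the congruences. The diagonal $\mathbf x_1=\cdots=\mathbf x_s$ is a smooth closed subvariety of $U$ of codimension $(s-1)j$. Choose a birational morphism $\sigma:X'\to X$ from a smooth projective variety with two properties: over $U$ it is the blow-up of the diagonal, and the reduced inverse image $D'$ of $D$ has simple normal crossings.

Let $E$ be the closure in $X'$ of the exceptional divisor of that blow-up. Since $D$ does not meet $U$, Lemma 1 and the formula for the canonical divisor of a blow-up give
$$K_{X'}+D'=\sigma^*(K_X+D)+\big((s-1)j-1\big)E+E',\tag{6}$$
with $E'$ effective. The point $P$ lifts to a generic point $P'\in X'(\mathbb Q_H)$.

We claim that
$$h_E(P')\ge\log q-O(1)\ge\eta H-O(1).\tag{7}$$
For some ordinary positive integer $N$, the varieties $X$ and $X'$ and the morphism $\sigma$ extend to projective models over $\mathbb Z[1/N]$. We may assume that $\mathcal U^s[1/N]$ is open in the model of $X$. We may also assume that $E$ extends to an effective Cartier divisor $\mathcal E$ which, over $\mathcal U^s[1/N]$, is the inverse image of the diagonal. The prime $q$ is infinite, so it does not divide $N$.

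By Lemma 7(i), the reduction of $P$ modulo $q$ lies on the diagonal of $\mathcal U^s$. Hence the reduction of $P'$ lies on $\mathcal E$. The point $P'$ itself does not lie on $E$. The local height of $P'$ at $q$ with respect to $\mathcal E$ is thus at least $\log q$. Since $E$ is effective, the sum of the remaining local heights is bounded below. This proves (7).

Finally, the points $\mathbf x_a$ have integer coordinates, so $N_\Pi(\mathbf x_a)=O(1)$. Since $D'\le\sum_a(\phi_a\sigma)^*\Pi$, the quantity $N_{D'}(P')$ is bounded above by a real constant. Lemma 5(ii) gives
$$h_{K_{X'}+D'}(P')\le o(H).$$
On the other hand, (5), (6), (7) and Lemma 5(i) applied to $E'$ give
$$h_{K_{X'}+D'}(P')\ge\Big(\big((s-1)j-1\big)\eta-c_0\Big)H+o(H).$$
These two inequalities contradict (4). Hence $Y$ is exceptional. ∎

*Proof of Theorem 3.* Suppose that the theorem fails for some $n$, $d$ and $\epsilon$. Then for each $\nu\in\mathbb N$ there are a number $B_\nu\ge1$ and a polynomial $f_\nu$ of degree $d$, with strongly anisotropic leading form $F_\nu$, having more than $\nu B_\nu^\epsilon$ integer zeros of norm at most $B_\nu$. There are at most $(3B_\nu)^n$ integer points of that size, so $B_\nu\to\infty$.

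Let $f$, $F$, $B$ and $\mathcal S$ be the ultraproducts of the $f_\nu$, the $F_\nu$, the $B_\nu$ and these sets of zeros. Then $F$ is the leading form of $f$, and $\delta(\mathcal S)\ge\epsilon$. The Proposition gives an exceptional variety over ${}^*\mathbb Q$ that lies in $f=0$ and has dense rational points. By Theorem 2, applied over ${}^*\mathbb Q$, there is a rationally connected variety $Z$ over ${}^*\mathbb Q$ with a morphism to $F=0$.

The variety $Z$ and this morphism spread out over a finitely generated $\mathbb Q$-subalgebra $R_1$ of ${}^*\mathbb Q$ containing the coefficients of $F$. Rational connectedness is an open condition in smooth projective families [15, IV.3.11]. After enlarging $R_1$, we may thus assume that every fibre over $\operatorname{Spec}R_1$ is a rationally connected variety.

The algebra $R_1$ is finitely presented. So its inclusion in ${}^*\mathbb Q$ yields, for all $\nu$ in some member of the ultrafilter, a homomorphism $R_1\to\mathbb Q$ taking $F$ to $F_\nu$. The corresponding fibre is a rationally connected variety over $\mathbb Q$ with a morphism to $F_\nu=0$. This contradicts the choice of $f_\nu$. ∎

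*Proof of Theorem 4.* Suppose that the theorem fails for some $d$ and $\epsilon$. Then for each $\nu$ there are $F_\nu$, $m_\nu$ and $B_\nu$ such that more than $\nu B_\nu^\epsilon$ solutions of $F_\nu(\mathbf x)=m_\nu$ of norm at most $B_\nu$ are not $\nu$-parametric. Form the ultraproducts $F$, $m$, $B$ and $\mathcal S$ as before. The Proposition gives an exceptional variety $Y$ in the surface $F=m$, with $\mathcal S\cap Y$ dense in $Y$.

The projective surface $F=mX_0^d$ is smooth, and so is its curve $D$ at infinity. Its divisor $K+D$ is $d-3$ times a hyperplane section. The surface $F=m$ is therefore not exceptional, and $Y$ is a curve.

A model $(X,D_X)$ of this curve satisfies $\deg K_X+\deg D_X<0$ and $\deg D_X\ge1$. Hence $X$ has genus 0 and $D_X$ is a single rational point. So the normalization of $Y$ is a non-constant map $\mathbf p:\mathbb A^1\to\mathbb A^3$, given by polynomials over ${}^*\mathbb Q$ of some ordinary degree $e$, with $F(\mathbf p(U))=m$.

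Since $\mathbf p$ is birational onto $Y$, some point of $\mathcal S$ equals $\mathbf p(u)$ with $u\in{}^*\mathbb Q$. For all $\nu$ in some member of the ultrafilter, the $\nu$-th term of this point is an $e$-parametric solution of $F_\nu(\mathbf x)=m_\nu$. Taking such a $\nu\ge e$ gives a contradiction. ∎
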